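\documentclass[12pt, letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\alg}{\mathrm{ALG}}
\newcommand{\opt}{\mathrm{OPT}}

\title{Edge-weighted Online Matching Attains $1-\frac1e$\\ at Constant Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For edge-weighted online bipartite matching with free disposal, the competitive ratio $1-\frac1e$ is known to be achievable in the limit where the capacities of the offline vertices tend to infinity.
We show that no limit is needed.
There is an absolute constant $k_0$ such that the optimal randomized ratio is exactly $1-\frac1e$ whenever all capacities are at least $k_0$.
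More generally, with unit capacities, an online algorithm can earn a $1-\frac1e$ fraction of every fractional matching whose entries are at most $1/k_0$.
The main ingredient is a multiway online correlated selection (OCS) in which the offline vertices hold ranks that track their current values and yet remain exactly independent.
Independence is restored after every arrival by optimal transport.
The result is information-theoretic, and the optimal ratio for small capacities remains open.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In edge-weighted online bipartite matching, also called Display Ads, a set $L$ of offline vertices is known in advance, and each $i\in L$ has an integer capacity $k_i\ge1$.
Online vertices $j=1,2,\dots,n$ arrive in an order fixed by an oblivious adversary.
Vertex $j$ reveals a weight $w_{ij}\ge0$ for every $i\in L$, and must be assigned at once to at most one offline vertex.
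Under \emph{free disposal}, vertex $i$ may receive any number of online vertices, and its $k_i$ heaviest edges count.
An algorithm is $\Gamma$-competitive if its expected total weight is at least $\Gamma$ times the offline optimum on every input.

Greedy is $\frac12$-competitive.
In the other direction, no ratio above $1-\frac1e$ is possible for any common capacity $k$.
To see this, repeat every online vertex $k$ times in the hard instances of \citet{KVV90}.
The expected assignment of an algorithm, divided by $k$, is then a fractional online algorithm for the original instances, and these obey the same bound \citep{KP00,MSVV07}.

\citet{FKMMP09} obtain the ratio $1-(1+\frac1k)^{-k}$ when all capacities are at least $k$.
It tends to $1-\frac1e$ as $k\to\infty$, and equals $\frac12$ for $k=1$.
The barrier of $\frac12$ was broken by \citet{Zad17}, \citet{HT19} and \citet{Huang19}, whose work led to the notion of online correlated selection (OCS); see \citet{FHTZ22} for the combined version.
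Stronger forms of OCS raised the ratio to $0.519$ \citep{Gao21}, $0.5368$ \citep{BC21}, and $0.556$ \citep{HPYZ26}.
The current record is $0.6$, by a computer-assisted proof of \citet{FH26}.

The question behind this line of work is whether edge weights and integrality together cost anything, that is, whether $1-\frac1e$ can be attained.
The answer is not a foregone conclusion.
For the sister problem AdWords, where $1-\frac1e$ is also the large-market ratio, \citet{PZ26} show that it cannot be attained with general bids.
To our knowledge, the optimal ratio of Display Ads was not known for any finite capacity.
We determine it for all but finitely many.

\begin{theorem}
\label{thm:main}
There is an absolute constant $k_0$ such that edge-weighted online bipartite matching with free disposal has a $(1-\frac1e)$-competitive randomized algorithm when all capacities are at least $k_0$.
\end{theorem}

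Theorem~\ref{thm:main} is a consequence of a statement about unit capacities.
Call a fractional matching $(m_{ij})$ \emph{$\delta$-spread} if $m_{ij}\le\delta$ for all $i$ and $j$.
Let $\opt_\delta$ be the largest weight of such a matching.

\begin{theorem}
\label{thm:spread}
There are an absolute constant $\delta>0$ and a randomized online algorithm for unit capacities such that $\E[\alg]\ge(1-\frac1e)\,\opt_\delta$ on every input.
\end{theorem}

To deduce Theorem~\ref{thm:main}, let $k_0=\lceil1/\delta\rceil$ and split each $i$ into $k_i$ copies of capacity one.
Dividing every edge of an optimal solution evenly among the copies gives a $\delta$-spread matching of the same weight.
The $k_i$ heaviest edges received by $i$ weigh at least as much as the edges kept by its copies.
In the same way, Theorem~\ref{thm:spread} gives the ratio $1-\frac1e$ with unit capacities if every weight vector that arrives does so at least $k_0$ times, in any order.

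The theorems have three limitations.
They do not settle the case of unit capacities against the unrestricted optimum, where the best ratio still lies between $0.6$ and $1-\frac1e$.
The constant $k_0$ is large, and we do not compute it.
Finally, the algorithm comes from a minimax argument, and we make no claim about its running time.

The proof has two ingredients.
The first is a multiway OCS.
As in Ranking \citep{KVV90}, every offline vertex holds a uniformly random rank.
As in \citet{HPYZ26}, an arrival goes to the winner of a race of exponential clocks.
With edge weights, a winner has to compete again later, and its rank ought to reflect what it has won.
This feedback correlates the ranks of different vertices; the clocks of \citet{BC21} and \citet{HPYZ26} avoid the problem by ignoring the outcomes.
We keep the feedback, and show that the ranks can be redrawn after each round so that they are again exactly independent.
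As a result, the rounding loss of a vertex is of the order of the sum of the squares of its fractional shares.

The second ingredient is posterior matching \citep{KMPS26}, which gives each vertex its conditional expected share in the benchmark.
We show that against a spread benchmark this rule beats $1-\frac1e$ by a surplus that is a large multiple of the same sum of squares.
Both the loss and the surplus may be arbitrarily small.
It is because they can be compared with each other that the final ratio has no error term.

Section~\ref{sec:prelim} collects the preliminaries.
Section~\ref{sec:algorithm} proves Theorem~\ref{thm:spread}, using the OCS as a black box.
Section~\ref{sec:ocs} constructs and analyzes the OCS.

\section{Preliminaries}
\label{sec:prelim}

From now on all capacities are one, and $\Gamma=1-\frac1e$.
We write $\|X\|_r=(\E|X|^r)^{1/r}$.
The letter $C$ denotes absolute constants whose value may change from line to line.

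\subsection{CCDF Viewpoint}

We account for the objective level by level, following \citet{DHKMY16} and \citet{Huang19}.
Given an offline vertex $i$ and a level $u>0$, call round $j$ \emph{high} if $w_{ij}\ge u$, and \emph{low} otherwise.
For a fixed input, let $p_i(u)$ be the probability that $i$ receives no online vertex in a high round.
For a fractional matching $m$, let $O_i(u)$ be the sum of $m_{ij}$ over the high rounds.
Then
\begin{equation}
\label{eqn:ccdf}
\E[\alg]=\sum_{i\in L}\int_0^\infty\big(1-p_i(u)\big)\,du,
\qquad
\sum_{i,j}w_{ij}m_{ij}=\sum_{i\in L}\int_0^\infty O_i(u)\,du .
\end{equation}

\subsection{Posterior Matching}

The following use of the minimax theorem, and the rule \eqref{eqn:posterior} below, are taken from the framework of \citet{KMPS26}.

\begin{lemma}
\label{lem:minimax}
Fix $L$.
Suppose that for every finitely supported distribution over inputs, some online algorithm has $\E[\alg]\ge\Gamma\cdot\E[\opt_\delta]$.
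Then one randomized online algorithm has $\E[\alg]\ge\Gamma\cdot\opt_\delta$ on every input.
\end{lemma}

\begin{proof}
A randomized online algorithm specifies, for each finite input, a distribution over its finitely many assignments, consistently under taking prefixes.
These specifications form a compact convex subset of a product of simplices.
For each input, $\E[\alg]$ is a continuous affine function on this set.
By the minimax theorem, the required inequalities can be met for any finite set of inputs.
By compactness, they can all be met.
\end{proof}

Fix a finitely supported distribution, and pad its inputs to a common length $n$ with online vertices of weight zero.
Let $\mathcal F_j$ be generated by the first $j$ arrivals.
Let $m$ be an optimal $\delta$-spread matching of the realized input.
Define the \emph{shares}
\begin{equation}
\label{eqn:posterior}
x_{ij}=\E[m_{ij}\mid\mathcal F_j].
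\end{equation}
They can be computed online, and they satisfy $x_{ij}\le\delta$ and $\sum_ix_{ij}\le1$.

When $i$ is fixed, we drop it from the notation and write $m(J)=\sum_{j\in J}m_j$ and $x(J)=\sum_{j\in J}x_j$.
A random set $J$ of rounds is \emph{adapted} if $\{j\in J\}\in\mathcal F_j$ for all $j$.

\begin{lemma}
\label{lem:posterior}
If each $c_j$ is $\mathcal F_j$-measurable, then $\E\sum_jc_jm_j=\E\sum_jc_jx_j$.
Further, let $s$ be a stopping time, let $J$ be an adapted set of rounds after $s$, and let $\lambda\ge0$ be $\mathcal F_s$-measurable.
Then
\[
\E\big[m(J)\cdot\one[x(J)\le\lambda]\bigm|\mathcal F_s\big]\le\lambda .
\]
\end{lemma}

\begin{proof}
The identity is the tower rule.
For sums over $j>s$ it also holds conditionally on $\mathcal F_s$.
Apply it with $c_j$ the indicator that $j\in J$ and $x(J\cap[1,j])\le\lambda$.
\end{proof}

\subsection{Three Classical Facts}

\paragraph{Kantorovich Duality.}
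Let $\mu$ be a distribution with finite support, and let $f(U,v)$ be continuous in $U\in[0,1]^d$ for each $v$.
Then there are a function $\psi$ on the support of $\mu$ and a coupling of a uniform $U$ with $v\sim\mu$, under which $v$ almost surely minimizes $f(U,\cdot)-\psi(\cdot)$ over that support \citep[Theorem~5.10]{Villani09}.

\paragraph{Strassen's Theorem.}
Let $b$ and $B$ be random variables in $[0,1]$ with $\E(b-s)^+\le\E(B-s)^+$ for all $s\in[0,1]$.
Then they can be coupled so that $\E[B\mid b]\ge b$ \citep{Strassen65}.

\paragraph{Burkholder's Inequality.}
For $r\ge2$, martingale differences $X_j$ satisfy $\|\sum_jX_j\|_r^2\le C_r\sum_j\|X_j\|_r^2$, where $C_r$ depends only on $r$.
This is the square function inequality \citep{Burkholder73} followed by the triangle inequality.

\section{Online Matching Algorithm}
\label{sec:algorithm}

\subsection{Algorithm}
\label{sec:bookkeeping}

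A \emph{multiway OCS} receives the weights and shares of each round, and immediately selects at most one offline vertex.
Our algorithm passes the shares \eqref{eqn:posterior} to the OCS of Section~\ref{sec:ocs} and follows its selections.
The shares do not depend on the random bits of the OCS.

To state what the OCS guarantees, we need some bookkeeping.
It uses absolute constants $C_1$ and $\kappa\le\frac14$ with $C_1(4\kappa)^3\le\frac12$, and a parameter $0<\varepsilon\le\kappa^2/32$.
Fix a vertex $i$ and a level $u$.
We track a nominal probability $z_j$ that the level is uncovered, its complement $y_j=1-z_j$, and a proxy $V_j$ for the variance caused by rounding.
Start with $z_0=1$ and $V_0=0$.
\begin{itemize}
\item In a high round, let $d_j=\min\{x_j,\varepsilon z_{j-1}\}$, $z_j=z_{j-1}-d_j$, and $V_j=V_{j-1}+d_j^2$.
\item In a low round, let $z_j=z_{j-1}$ and $V_j=V_{j-1}+(x_jy_j)^2$.
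\item Let $\tau$ be the first round with $V_\tau\ge\kappa^2z_\tau^2$, or $\infty$ if there is none.
After round $\tau$, the two rules above no longer apply, and $z_j$ and $V_j$ stay constant.
\end{itemize}
Thus $\tau$ is the time when the noise becomes comparable to what is left to cover.

Split the high rounds into three adapted sets.
Let $J_1$ consist of those with $j\le\tau$ and $d_j=x_j$, let $J_2$ consist of the other ones with $j\le\tau$, and let $J_3$ consist of those with $j>\tau$.
For $j\in J_1\cup J_2$ we have $\sqrt{V_j}\le(\kappa+\varepsilon)z_{j-1}\le4\kappa z_j$, so
\[
\theta_j:=C_1\big(\sqrt{V_j}/z_j\big)^3\le\tfrac12 .
\]
Finally, define
\[
\hat z_j=z_j+\sum_{l\in J_1\cup J_2,\ l\le j}\theta_ld_l,
\qquad
\Lambda=\sum_{j\text{ low}}x_jy_j,
\qquad
\ell(\eta)=\sum_{j\in J_3}\min\Big\{\frac{x_j}{\eta},1\Big\}.
\]
We write $z,\hat z,y,V$ for the values after the last round, and $p=p_i(u)$.
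Let $\eta_*=10^{-5}$ and $\ell_*=5100$.

\begin{lemma}
\label{lem:ocs}
The constants $C_1$ and $\kappa$ can be chosen so that the following holds for every $\varepsilon\le\kappa^2/32$ and every $\delta$ that is small enough in terms of $\varepsilon$.
There is a multiway OCS such that, for any fixed sequence of rounds with shares at most $\delta$, any vertex $i$, and any level $u$:
\begin{enumerate}[label=(\alph*)]
\item $p\le\hat z+\Lambda/100$.
\end{enumerate}
Suppose further that $\tau<\infty$, $\Lambda\le300z$, and $z\le\eta\le\eta_*$.
\begin{enumerate}[label=(\alph*),start=2]
\item If $\ell(\eta)\ge\ell_*$, then $p\le Cz^3/\eta^2+\Lambda/50$.
\item If $\ell(\eta)<\ell_*$ and $x_j>\eta$ for some $j\in J_3$, then $p\le Cz\,(z/\eta)^{1/4}$.
\end{enumerate}
The constant $C$ does not depend on $\varepsilon$ or $\delta$.
\end{lemma}

The proof is deferred to Section~\ref{sec:ocs}.
We record a few elementary properties of the bookkeeping.

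\begin{lemma}
\label{lem:elementary}
We have $z_j\le\hat z_j\le3z_j$ for all $j$, $\sum_{j\in J_1\cup J_2}\theta_jd_jz_j\le CV$, and $|J_2|\le\kappa^2/\varepsilon^2+1$.
\end{lemma}

\begin{proof}
Let $j\in J_1\cup J_2$, and let $l$ range over the rounds of $J_1\cup J_2$ up to $j$.
Since $z_l\ge z_{l-1}/2$,
\[
\sum_l\theta_ld_l\le8C_1V_j^{3/2}\int_{z_j}^1\frac{ds}{s^3}\le4\theta_jz_j,
\qquad
\sum_l\theta_ld_lz_l\le4C_1V_j^{3/2}\int_{z_j}^1\frac{ds}{s^2}\le16\kappa C_1V_j .
\]
This gives the first two claims.
For $j<\tau$, each round of $J_2$ up to $j$ contributes at least $\varepsilon^2z_j^2$ to $V_j<\kappa^2z_j^2$.
This gives the third.
\end{proof}

\subsection{Analysis}

Fix $i$ and $u$.
In this subsection, expectations are over the random input.
Let $O=O_i(u)$ and $O_r=m(J_r)$, so that $O=O_1+O_2+O_3\le1$.
By \eqref{eqn:ccdf} and Lemma~\ref{lem:minimax}, it suffices to prove
\begin{equation}
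\label{eqn:goal}
\E[p]\le\E[1-\Gamma O].
\end{equation}
We take $\delta$ small enough that $\delta\le\varepsilon/4$, that $\ell_*\delta\le\frac18$, and, by Lemma~\ref{lem:elementary}, that $O_2\le\frac18$.

Define the \emph{surplus} $S=S_1+S_2+S_3$ by
\[
S_1=\sum_{j\in J_1}m_j(z_j-z),
\qquad
S_2=\sum_{j\in J_2}d_jz_j,
\qquad
S_3=(1-O)\,y .
\]
Let $m^{<j}$ and $m^{>j}$ be the total mass $m$ of the rounds of $J_1$ before and after $j$, respectively.
Exchanging the order of summation gives the first relation below, and Lemma~\ref{lem:posterior} gives the second:
\begin{equation}
\label{eqn:surplus}
S_1=\sum_{j\in J_1\cup J_2}d_j\,m^{<j},
\qquad
\E[\Lambda]=\E\sum_{j\text{ low}}m_jy_j\le\E[S_3].
\end{equation}
We first show that the right-hand side of \eqref{eqn:goal} contains a constant fraction of $S$.
We then charge every error term to $S$.

\subsubsection{Extracting the Surplus}

\begin{lemma}
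\label{lem:extract}
$\E[1-\Gamma O]\ge\E\big[\hat z(1-O_2-O_3)\big]+\frac16\E[S]-C\,\E[V]$.
\end{lemma}

\begin{proof}
Let $\Psi(s)=1-e^{-s}$ and $\Phi(s)=s-\Psi(s)$, so that $\Phi'=\Psi$ and $\Phi(1)=1-\Gamma$.
We have the identity
\[
1-\Gamma O=\big(\Phi(1)-\Phi(\hat z)\big)+\hat z-O\,\Psi(\hat z)+(1-O)\big(\Psi(1)-\Psi(\hat z)\big).
\]
By the convexity of $\Phi$, the bound $\Psi(s)\le s$, and Lemma~\ref{lem:elementary},
\[
\Phi(1)-\Phi(\hat z)\ge\sum_{j\in J_1\cup J_2}(1-\theta_j)d_j\Psi(\hat z_j)
\ge\sum_{j\in J_1}x_j\Psi(\hat z_j)+\sum_{j\in J_2}d_j\Psi(\hat z_j)-CV .
\]
The sum over $J_2$ is at least $S_2/2$, because $\Psi(s)\ge s/2$ on $[0,1]$.
In the sum over $J_1$, replacing $x_j$ by $m_j$ does not change the expectation.

Since $\Psi'\ge1/e$ on $[0,1]$ and every $\theta_l\le\frac12$, we have $\Psi(\hat z_j)-\Psi(\hat z)\ge(z_j-z)/6$ for all $j\ge0$.
Hence
\[
\sum_{j\in J_1}m_j\Psi(\hat z_j)-O_1\Psi(\hat z)\ge\frac{S_1}6,
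\qquad
(1-O)\big(\Psi(1)-\Psi(\hat z)\big)\ge\frac{S_3}6 .
\]
What remains of the identity is $\hat z-(O_2+O_3)\Psi(\hat z)\ge\hat z(1-O_2-O_3)$.
\end{proof}

\subsubsection{Comparing the Variance with the Surplus}

The next lemma is the main use of the bound $m_j\le\delta$.
A spread benchmark cannot fill a vertex in one round.
So if it uses a round with share $x_j$, it is likely either to have used many earlier rounds, or to use later rounds whose total share is far more than $x_j$.

\begin{lemma}
\label{lem:variance}
$\E[V]\le C\varepsilon\,\E[S]$.
\end{lemma}

\begin{proof}
The low rounds contribute at most $\delta\Lambda$ to $V$, and the rounds of $J_2$ at most $2\varepsilon S_2$.

Call $j\in J_1$ \emph{late} if $V_j\ge\kappa^2z_{j-1}^2/16$, and \emph{early} otherwise.
If $j$ is the first late round, then all late rounds together contribute at most $\varepsilon z_{j-1}^2\le16\varepsilon V/\kappa^2\le V/2$.

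The early rounds form an adapted set, so their expected contribution is
\[
X:=\E\sum_{j\text{ early}}x_j^2=\E\sum_{j\text{ early}}m_jx_j .
\]
We assign each term $m_jx_j$ to the first of the following cases that applies.

\emph{Case 1: $z_j-z\ge x_j/(4\varepsilon)$.}
These terms sum to at most $4\varepsilon S_1$.

\emph{Case 2: $m^{<j}\ge\frac18$.}
By $m_j\le\delta$ and \eqref{eqn:surplus}, these terms sum to at most $8\delta S_1$.

\emph{Case 3: $O<\frac12$.}
These terms sum to at most $\delta y\le2\delta S_3$.

\emph{Case 4: $\tau<\infty$.}
As Case 1 fails, $z>z_j-z_{j-1}/4\ge z_{j-1}/2$, and so $V\ge\kappa^2z_{j-1}^2/4$.
We have $V_j<\kappa^2z_{j-1}^2/16$, and the later high rounds add at most $\varepsilon z_{j-1}^2\le\kappa^2z_{j-1}^2/16$.
The low rounds therefore add at least $\kappa^2z_{j-1}^2/8$.
They add at most $\Lambda^2$, so $x_j\le\varepsilon z_{j-1}\le3\varepsilon\Lambda/\kappa$.
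These terms sum to at most $3\varepsilon\Lambda/\kappa$.

\emph{Case 5: none of the above.}
Now $O_3=0$ and $O\ge\frac12$, while each of $O_2$, $m_j$ and $m^{<j}$ is at most $\frac18$.
Thus $m^{>j}\ge\frac18$, although the rounds of $J_1$ after $j$ have total share at most $z_j-z<x_j/(4\varepsilon)$.
By Lemma~\ref{lem:posterior}, this has probability at most $2x_j/\varepsilon$ given $\mathcal F_j$.
Since $m_j\le\delta$, the expected sum of these terms is at most $(2\delta/\varepsilon)X\le X/2$.

Together with \eqref{eqn:surplus}, the five cases give $X\le C\varepsilon\,\E[S]$, and the lemma follows.
\end{proof}

The benchmark mass in $J_2$ is handled similarly.

\begin{lemma}
\label{lem:capped}
$\E\big[\hat z\,O_2\cdot\one[O_3<\frac14]\big]\le C(\delta/\varepsilon)\,\E[S]$.
\end{lemma}

\begin{proof}
We have $\hat zO_2\le3\delta\sum_{j\in J_2}z_j$, and $z_j\le d_j/\varepsilon$ for $j\in J_2$.
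The terms $z_j$ with $m^{<j}\ge\frac18$ sum to at most $8S_1/\varepsilon$, by \eqref{eqn:surplus}.
The rounds of $J_1$ after $j$ have total share at most $z_j$, so $\Pr[m^{>j}\ge\frac18\mid\mathcal F_j]\le8z_j$.
Hence the terms with $m^{>j}\ge\frac18$ have expected sum at most $8\,\E\sum_{j\in J_2}z_j^2\le8\,\E[S_2]/\varepsilon$.
If there is any other term and $O_3<\frac14$, then $O<\frac58$, and the entire sum is at most $y/\varepsilon\le3S_3/\varepsilon$.
\end{proof}

\subsubsection{Bounding the Uncovered Probability}

\begin{lemma}
\label{lem:uncovered}
$\E[p]\le\E\big[\hat z(1-O_3)\cdot\one[O_3<\frac14]\big]+C\,\E[V]+\frac1{50}\E[\Lambda]$.
\end{lemma}

\begin{proof}
Let $\Delta=p-\hat z(1-O_3)\one[O_3<\frac14]-\Lambda/50$.
If $\tau=\infty$, then $O_3=0$, and $\Delta\le0$ by Lemma~\ref{lem:ocs}(a).
So suppose $\tau<\infty$, and condition on $\mathcal F_\tau$.
This fixes $z$, $\hat z$ and $V\ge\kappa^2z^2$.
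It is enough to show that the conditional expectation of $\Delta^+$ is at most $Cz^2$.

Let $\bar\eta=C_2z$, where the absolute constant $C_2\ge1$ is so large that the terms $Cz^3/\bar\eta^2$ and $Cz(z/\bar\eta)^{1/4}$ in Lemma~\ref{lem:ocs} are at most $z/2$.
If $\bar\eta>\eta_*$, then $\Delta\le1\le Cz^2$, so assume $\bar\eta\le\eta_*$.
If $\Lambda>300z$, then $p\le3z+\Lambda/100\le\Lambda/50$ and $\Delta\le0$.
Thus we only need to bound $\Delta$ on inputs with $\Lambda\le300z$.

\emph{Case 1: $O_3<\frac14$.}
If part (b) or (c) of Lemma~\ref{lem:ocs} applies at $\bar\eta$, then $p\le z/2+\Lambda/50$ and $\Delta\le0$.
Otherwise $x(J_3)\le\ell_*\bar\eta$, and part (a) gives $\Delta\le3zO_3$.
By Lemma~\ref{lem:posterior}, this case contributes at most $3z\ell_*\bar\eta\le Cz^2$.

\emph{Case 2: $O_3\ge\frac14$.}
If $\ell(\eta)<\ell_*$, then fewer than $\ell_*$ rounds of $J_3$ have $x_j>\eta$, and their mass is at most $\frac18$.
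The other rounds of $J_3$ then have mass at least $\frac18$ and total share at most $\ell_*\eta$.
By Lemma~\ref{lem:posterior},
\begin{equation}
\label{eqn:short-tail}
\Pr\big[O_3\ge\tfrac14\text{ and }\ell(\eta)<\ell_*\bigm|\mathcal F_\tau\big]\le8\ell_*\eta .
\end{equation}
Let $\eta_r=2^rz$, and let $q$ be the largest index with $\eta_q\le\eta_*$.
Apply part (b) at the largest $r\le q$ with $\ell(\eta_r)\ge\ell_*$, or part (a) if there is no such $r\ge0$.
This gives
\[
\Delta\le3z\cdot\one[\ell(\eta_0)<\ell_*]
+\sum_{0\le r<q}\frac{Cz^3}{\eta_r^2}\cdot\one[\ell(\eta_{r+1})<\ell_*]
+\frac{Cz^3}{\eta_q^2}.
\]
By \eqref{eqn:short-tail} and $\eta_q>\eta_*/2$, this case contributes at most $Cz^2\big(1+\sum_r2^{-r}\big)\le Cz^2$.
\end{proof}

\subsection{Choosing the Parameters: Proof of Theorem~\ref{thm:spread}}

Since $O_2+O_3\le1$, we have
\[
\hat z(1-O_2-O_3)\ge\big(\hat z(1-O_3)-\hat zO_2\big)\cdot\one[O_3<\tfrac14].
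\]
Combining this with Lemmas~\ref{lem:extract}--\ref{lem:uncovered} and \eqref{eqn:surplus} yields
\[
\E[1-\Gamma O]-\E[p]\ge\Big(\frac16-\frac1{50}-C\varepsilon-\frac{C\delta}{\varepsilon}\Big)\E[S].
\]
Choose $\varepsilon\le\kappa^2/32$ with $C\varepsilon\le\frac1{20}$.
Then choose $\delta$ with $C\delta/\varepsilon\le\frac1{20}$, and small enough for the earlier requirements.
The right-hand side is nonnegative, which proves \eqref{eqn:goal} and the theorem.
\qed

\section{Online Correlated Selection with Independent Ranks}
\label{sec:ocs}

This section proves Lemma~\ref{lem:ocs}.
The weights and shares are now fixed, and all randomness belongs to the OCS.
We add to $L$ a dummy vertex whose weights are zero and whose share makes $\sum_ix_{ij}=1$.
Its share may exceed $\delta$, and we claim nothing about it.

\subsection{Algorithm}

The OCS stores, for every vertex $i$, a rank $U_i\in[0,1]$ and the weight $v_i$ of the last edge that $i$ received.
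Initially $v_i=0$.
The matching itself keeps the heaviest edge, so $p_i(u)\le\Pr[v_i<u]$ at every moment.

Call a joint distribution of $(U,v)$ a \emph{sorted ranking} if
\begin{itemize}
\item the ranks $U_i$ are independent and uniform on $[0,1]$; and
\item for every $i$ and $u$, there is a function $b_{iu}$ of the other ranks $U_{-i}$, with values in $[0,1]$, such that almost surely $v_i<u$ if and only if $U_i<b_{iu}(U_{-i})$.
\end{itemize}
In words, given the other ranks, a smaller rank means a smaller value.
Each round selects a vertex by a race that favors small ranks, and then restores a sorted ranking.
See Algorithm~\ref{alg:ocs}.

\begin{algorithm}[t]
\caption{Multiway OCS with Independent Ranks}
\label{alg:ocs}
\medskip
\textbf{State variables:}
\begin{itemize}[itemsep=0pt]
\item Values $v_i$, initially $0$, and ranks $U_i$, initially independent and uniform.
\item The list $H$ of past winning times, initially empty.
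\end{itemize}
\textbf{On receiving weights $(w_{ij})_i$ and shares $(x_{ij})_i$:}
\begin{enumerate}[itemsep=0pt]
\item Give vertex $i$ the clock $-\ln(1-U_i)/x_{ij}$, or $\infty$ if $x_{ij}=0$.
\item Let $T$ be the smallest clock and $I$ its owner. Select $I$.
\item Set $v_I=w_{Ij}$, and append $T$ to $H$.
\item Apply Lemma~\ref{lem:rerank} to the distribution of the state given $H$, with the variables $\beta_{iu}$ from the proof of Lemma~\ref{lem:invariant}.
Redraw $U$ from the resulting sorted ranking, conditioned on the current $v$.
\end{enumerate}
\smallskip
\end{algorithm}

For $0\le x<1$, let $\mathcal A(x)$ be the distribution of $e^{-xT}$, where $T$ is exponential with rate $1-x$.
Its mean is $1-x$.
The key step is the next lemma.
In effect, it inserts the winner among the ranks at the position that its new weight calls for, for all vertices and levels at once.

\begin{lemma}
\label{lem:rerank}
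Let $x$ be a probability vector on $L$.
For each $i$, let $W_i\subset[0,\infty)$ be a finite set containing $0$ and a given number $w_i$, and assume $x_i<1$ unless $W_i=\{0\}$.
Let $(I,\tilde U,v)$ be random, with $v_i\in W_i$, $\Pr[I=i]=x_i$, and $v_I=w_I$.
Assume that given $I=i$, the coordinates of $\tilde U_{-i}$ are independent and uniform on $[0,1]$.
For every $i$ and $u\in W_i\setminus\{0\}$, let $\beta_{iu}$ be a random variable in $[0,1]$ such that
\[
\Pr\big[v_i<u,\ \tilde U_i>s\bigm|I\ne i\big]\le\E(\beta_{iu}-s)^+
\qquad\text{for all }s\in[0,1].
\]
With $a'\sim\mathcal A(x_i)$ independent of $\beta_{iu}$, let
\[
B_{iu}=\begin{cases}a'\beta_{iu}&u\le w_i,\\ 1-a'+a'\beta_{iu}&u>w_i.\end{cases}
\]
Then there is a sorted ranking $(U,v)$, with the same distribution of $v$, such that
\begin{equation}
\label{eqn:rerank}
\Pr[v_i<u,\ U_i>s]\le\E(B_{iu}-s)^+
\qquad\text{for all such }i,u\text{ and all }s\in[0,1].
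\end{equation}
\end{lemma}

\subsection{Restoring Independence: Proof of Lemma~\ref{lem:rerank}}

Let $\Pi$ be the set of couplings of a uniform $U\in[0,1]^L$ with the distribution of $v$.
It is convex and weakly compact.
The left-hand side of \eqref{eqn:rerank} is affine on $\Pi$, and it is continuous because $U_i$ has no atoms.

\paragraph{Step 1: A Weighted Sum of the Inequalities.}
For each pair $(i,u)$, let $g_{iu}$ be a smooth function on $[0,1]$ with $g_{iu}(0)=0$, $g_{iu}'\ge0$ and $g_{iu}''>0$.
We claim that some coupling in $\Pi$ satisfies
\begin{equation}
\label{eqn:weighted}
\sum_{i,u}\E\big[\one[v_i<u]\,g_{iu}'(U_i)\big]\le\sum_{i,u}\E\,g_{iu}(B_{iu}).
\end{equation}

We omit the subscripts $iu$ where no confusion arises.
Let $c=\one[u>w_i]$, and define
\[
G(b)=\E\,g\big(c+a'(b-c)\big),
\qquad
K(b)=\frac{G(b)-G(0)}{1-x_i}.
\]
Then $\E\,g(B)=\E\,G(\beta)$, $K'\ge0$ and $K''>0$.
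With $r=x_i/(1-x_i)$, we have $G(b)=\int_0^\infty e^{-t}g(c+e^{-rt}(b-c))\,dt$.
Integration by parts gives $G(b)+r(b-c)G'(b)=g(b)$, that is,
\begin{equation}
\label{eqn:resolvent}
(1-x_i)K(b)+x_i(b-c)K'(b)=g(b)-G(0).
\end{equation}

Apply Kantorovich duality to the cost
\[
f(U,v)=\sum_{i,u}\one[v_i<u]\,K_{iu}'(U_i).
\]
Take the resulting coupling and function $\psi$, and let $\varphi(U)=\min_v\,[f(U,v)-\psi(v)]$.

Fix $i$ and $U_{-i}$, and let $s<s'$.
The increase of $f$ as $U_i$ moves from $s$ to $s'$ depends only on $v_i$, and is strictly decreasing in $v_i\in W_i$.
So every minimizer at $s'$ has an $i$-th coordinate at least as large as that of every minimizer at $s$.
Hence there are thresholds $b_{iu}=b_{iu}(U_{-i})$, nondecreasing in $u$, such that all minimizers have $v_i<u$ when $U_i<b_{iu}$, and none does when $U_i>b_{iu}$.
It follows that
\begin{equation}
\label{eqn:ot-value}
\sum_{i,u}\E\,K(b)=\E f(U,v)=\E\,\varphi(U)+\E\,\psi(v).
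\end{equation}
It also follows that the Lipschitz function $t\mapsto\varphi(t,U_{-i})$ has derivative $\sum_u\one[t<b_{iu}]K_{iu}''(t)$ almost everywhere.

Let $s_i(U_{-i})=b_{iw_i}(U_{-i})$, or $0$ if $w_i=0$.
Thus $b_{iu}\le s_i$ when $c_{iu}=0$, and $b_{iu}\ge s_i$ when $c_{iu}=1$.
On the probability space of $(I,\tilde U,v)$, let $\hat U$ be $\tilde U$ with its $I$-th coordinate set to $s_I(\tilde U_{-I})$.
By the definition of $\varphi$,
\begin{equation}
\label{eqn:psi-bound}
\E\,\psi(v)\le\E f(\hat U,v)-\E\,\varphi(\hat U).
\end{equation}
Since $K'$ is nonnegative and nondecreasing, the hypothesis on $\beta$ gives $\E[\one[v_i<u]K'(\tilde U_i)\mid I\ne i]\le\E\,K(\beta)$.
Given $I=i$, we have $v_i=w_i$, and $\tilde U_{-i}$ is distributed as $U_{-i}$.
Therefore
\[
\E f(\hat U,v)\le\sum_{i,u}\Big((1-x_i)\,\E\,K(\beta)+x_i\,c\,\E\,K'(s_i)\Big).
\]
Next, every Lipschitz function $h$ satisfies $\int_0^1h(t)\,dt-h(s)=\int_0^1(\one[t>s]-t)h'(t)\,dt$.
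Hence
\begin{align*}
\E\,\varphi(U)-\E\,\varphi(\hat U)
&=\sum_ix_i\,\E\Big[\int_0^1\varphi(t,U_{-i})\,dt-\varphi(s_i,U_{-i})\Big]\\
&=\sum_{i,u}x_i\,\E\Big[c\big(K'(b)-K'(s_i)\big)-bK'(b)+K(b)\Big].
\end{align*}
Substitute the last two displays into \eqref{eqn:ot-value} and \eqref{eqn:psi-bound}.
The terms with $K'(s_i)$ cancel, and we obtain
\[
\sum_{i,u}\E\big[(1-x_i)K(b)+x_i(b-c)K'(b)\big]\le\sum_{i,u}(1-x_i)\,\E\,K(\beta).
\]
By \eqref{eqn:resolvent}, this says $\sum\E\,g(b)\le\sum\E\,G(\beta)$, which is \eqref{eqn:weighted}.

\paragraph{Step 2: All the Inequalities.}
A nonnegative combination of finitely many inequalities \eqref{eqn:rerank} has the form \eqref{eqn:weighted}, with each $g'$ a nonnegative nondecreasing step function.
Such a function can be approximated in $L^1[0,1]$ by the derivatives allowed in Step 1.
Both sides of \eqref{eqn:weighted} then change by at most the total $L^1$ error, uniformly over $\Pi$.
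By compactness, every such combination holds for some member of $\Pi$.
By the minimax theorem, any finitely many of the inequalities hold simultaneously.
By compactness again, the set $\Pi'\subseteq\Pi$ on which all of them hold is nonempty and compact.

\paragraph{Step 3: Sorting.}
Choose a member of $\Pi'$ that minimizes $\sum_{i,u}\int_0^1\Pr[v_i<u,\ U_i>s]\,ds$.
Fix $i$, and let $b_{iu}=\Pr[v_i<u\mid U_{-i}]$.
Redraw $U_i$ uniformly from the quantile interval of $v_i$ in its conditional distribution given $U_{-i}$.
This keeps $U$ uniform and preserves the distribution of $(U_{-i},v)$, so it does not affect the inequalities of other vertices.
It changes $\Pr[v_i<u,\ U_i>s\mid U_{-i}]$ to $(b_{iu}-s)^+$, the least possible value.
The new coupling thus lies in $\Pi'$.
Its objective is strictly smaller unless the events $v_i<u$ and $U_i<b_{iu}$ already agree almost surely for all $u$.
So the minimizer is a sorted ranking.
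\qed

\subsection{A Recursion for One Vertex and One Level}

Fix a vertex $i$ other than the dummy, and a level $u$.
A \emph{comparison process} is a sequence of random pairs $(T_j,a_j')$, on an auxiliary probability space, with the following two properties.
\begin{enumerate}[label=(P\arabic*)]
\item The $T_j$ are independent, and $T_j$ is exponential with rate $1-x_j$.
\item $a_j'\sim\mathcal A(x_j)$ is independent of $(T_1,\dots,T_j,a_1',\dots,a_{j-1}')$.
\end{enumerate}
We stress that $T_j$ may depend on $a_1',\dots,a_{j-1}'$.
This dependence is all that remains of the interaction between offline vertices.
Let $a_j=e^{-x_jT_j}$ and $B_0=1$, and define
\begin{equation}
\label{eqn:recursion}
\beta_j=\frac{(B_{j-1}-1+a_j)^+}{a_j},
\qquad
B_j=\begin{cases}a_j'\beta_j&j\text{ high},\\ 1-a_j'+a_j'\beta_j&j\text{ low}.\end{cases}
\end{equation}
These variables lie in $[0,1]$.

\begin{lemma}
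\label{lem:invariant}
After every round $j$, the entries of $H$ are independent exponentials with rate $1$, and $(U,v)$ is a sorted ranking given $H$.
Further, every pair $(i,u)$ has a comparison process such that, for almost all $h$ and all $s\in[0,1]$,
\[
\Pr[v_i<u,\ U_i>s\mid H=h]\le\E\big[(B_j-s)^+\bigm|(T_1,\dots,T_j)=h\big].
\]
\end{lemma}

\begin{proof}
We use induction on $j$; the case $j=0$ is clear.
Let $W_i$ consist of $0$ and the weights $w_{i1},\dots,w_{ij}$.
Levels with the same high rounds so far share one comparison process.
A level above all these weights has $B_j=1$, and the bound is trivial.
So only the levels in $W_i\setminus\{0\}$ need attention.

Condition on the list $h$ before round $j$.
The clocks are independent exponentials with rates $x_{ij}$.
Thus $T$ is exponential with rate $1$ and independent of $I$, and $\Pr[I=i]=x_{ij}$.
Define the residual ranks $\tilde U_i=1-(1-U_i)e^{x_{ij}T}$.
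By memorylessness, those with $i\ne I$ are independent and uniform given $(T,I)$.

Fix $(i,u)$, and let $b=b_{iu}(U_{-i})$.
Let $T^\circ$ be the smallest clock of a vertex other than $i$.
It is a function of $U_{-i}$, and it is exponential with rate $1-x_j$.
The induction hypothesis says that $\E(b-s)^+\le\E(B_{j-1}-s)^+$ for all $s\in[0,1]$, given $h$.

We extend the comparison process as follows, still given $h$.
Draw $(b,T^\circ)$ from its actual distribution.
Draw $B_{j-1}$ given $b$ from the coupling in Strassen's theorem.
Draw $a_1',\dots,a_{j-1}'$ from their existing conditional distribution given $h$ and $B_{j-1}$.
Finally, set $T_j=T^\circ$, and draw $a_j'$ independently.
The distribution of the first $j-1$ pairs is unchanged, and (P1) and (P2) hold.
By Jensen's inequality, for every real $s$,
\[
\E[(b-s)^+\mid h,T_j]\le\E[(B_{j-1}-s)^+\mid h,T_j].
\]

Let $a=e^{-x_jT^\circ}$.
Given $U_{-i}$, the event $I\ne i$ has probability $a$, and on this event $T=T^\circ$.
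Given $U_{-i}$, the event that $I\ne i$, $v_i<u$ and $\tilde U_i>s$ has probability $(b-1+a-as)^+$.
Therefore
\begin{align*}
\Pr\big[v_i<u,\ \tilde U_i>s\bigm|h,\,T=t,\,I\ne i\big]
&=\E\Big[\frac{(b-1+a-as)^+}{a}\Bigm|h,\,T^\circ=t\Big]\\
&\le\E\big[(\beta_j-s)^+\bigm|h,\,T_j=t\big].
\end{align*}
So, given $(h,t)$, Lemma~\ref{lem:rerank} applies with $\beta_{iu}$ distributed as $\beta_j$ given $(T_1,\dots,T_j)=(h,t)$.
Its conclusion completes the induction.
\end{proof}

Every object in this proof depends only on the rounds seen so far, so Algorithm~\ref{alg:ocs} is online.
The couplings from Strassen's theorem and Lemma~\ref{lem:rerank} are specified by Borel conditions.
They can therefore be chosen measurably in the list of winning times, up to a null set, by the Jankov--von Neumann selection theorem.

\subsection{Analysis: Proof of Lemma~\ref{lem:ocs}}

Fix $(i,u)$ and its comparison process.
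We skip the rounds with $x_j=0$, which change nothing.
Write
\[
A_j=\frac{a_j}{1-x_j},\qquad A_j'=\frac{a_j'}{1-x_j},\qquad \xi_j=1-a_j,\qquad \xi_j'=1-a_j'.
\]
We have $\E\,a_j^r=(1-x_j)/(1-x_j+rx_j)$ and $\xi_j\le x_jT_j$.
Hence, for small $\delta$ and $|r|\le40$,
\begin{equation}
\label{eqn:moments}
\E A_j=1,\qquad \E A_j^r\le e^{Cx_j^2},\qquad \|A_j-1\|_{40}+\|\xi_j\|_{40}\le Cx_j .
\end{equation}
The same holds for the primed variables.
The product $A_1\cdots A_t$ is the density of $H$ with respect to $(T_1,\dots,T_t)$.
So Lemma~\ref{lem:invariant} with $s=0$ gives $p\le\E[A_1\cdots A_tB_t]$ for every $t$.

\paragraph{Restricting to a Window.}
Let $t_1=n$ if $\tau=\infty$, let $t_1=\tau$ if round $\tau$ is high, and let $t_1=\tau-1$ if it is low.
Then $z_{t_1}=z$ and $\sqrt{V_{t_1}}\le4\kappa z$.
Let $t_0\le t_1$ be the largest index such that the low rounds in $(t_0,t_1]$ have total share at least $400$, or $0$ if there is none.
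Then $y_{t_0}\le\Lambda/400$.
By Lemma~\ref{lem:elementary},
\[
\omega:=\sum_{t_0<j\le t_1}x_j^2\le402\,\delta+\big(\kappa^2/\varepsilon^2+1\big)\delta^2 ,
\]
which is as small as we wish when $\delta$ is small in terms of $\varepsilon$.

Reweight the probability space by $A_1\cdots A_{t_0}$.
Properties (P1) and (P2) continue to hold for the rounds after $t_0$.
For $j\ge t_0$, let $M_j=A_{t_0+1}\cdots A_j$ and $N_j=M_jB_j$.
Then $p\le\E N_t$ for all $t\ge t_0$, and \eqref{eqn:recursion} becomes
\begin{equation}
\label{eqn:unnormalized}
N_{t_0}\le1,\qquad
N_j=A_j'\,(N_{j-1}-\xi_jM_{j-1})^++\one[j\text{ low}]\,\xi_j'M_j .
\end{equation}
For $t_0\le j\le t_1$, both $\|M_j\|_{40}$ and $\|1/M_j\|_{40}$ are at most $2$, by \eqref{eqn:moments}.

\paragraph{Linearizing the Recursion.}
For $t_0<j\le t_1$, let $\zeta_j=(d_j/x_j)\xi_j$ in a high round and $\zeta_j=\xi_j$ in a low round.
Starting from $Z_{t_0}=z_{t_0}$ and $R_{t_0}=y_{t_0}$, define
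\begin{align*}
Z_j&=A_j'\,(Z_{j-1}-\zeta_jM_{j-1})+\one[j\text{ low}]\,\xi_j'M_j,\\
R_j&=A_j'\,(R_{j-1}+e_j),
\qquad\text{where } e_j=\zeta_jM_{j-1}\cdot\one[Z_{j-1}<\zeta_jM_{j-1}].
\end{align*}
Then $R_j\ge0$ and $N_j\le Z_j+R_j$.
This follows by induction from $\zeta_j\le\xi_j$ and the inequality $(X-s)^+\le X-s+s\,\one[X<s]$, applied to $X=Z_{j-1}+R_{j-1}\ge0$.

Let $D_j=Z_j-z_jM_j$, so that $D_{t_0}=0$.
Using $\xi_j=x_j-(1-x_j)(A_j-1)$ and its primed version, we find
\[
D_j-D_{j-1}=(A_j-1)\,\gamma_jM_{j-1}+(A_j'-1)\,Q_j,
\]
where
\begin{align*}
\gamma_j&=(1-x_j)d_j/x_j-z_j, & Q_j&=D_{j-1}+(z_{j-1}-\zeta_j)M_{j-1} &&\text{in a high round},\\
\gamma_j&=y_j, & Q_j&=D_{j-1}-y_jM_{j-1} &&\text{in a low round}.
\end{align*}
By (P1), the first summands are martingale differences for the filtration of the $T_j$ alone.
By (P2), the second summands are martingale differences for the filtration of the pairs $(T_j,a_j')$.
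In particular $\E D_j=0$, and so $\E Z_j=z_j$.

We apply Burkholder's inequality to the two martingales separately.
In a high round, $x_jz_{j-1}\le d_j$ because $x_j\le\varepsilon$ and $z_{j-1}\le1$.
Hence
\[
\|D_j\|_{40}^2\le C(V_j-V_{t_0})+C\omega\max_{t_0\le l<j}\|D_l\|_{40}^2 .
\]
We may assume $C\omega\le\frac12$, and we have $V_j-V_{t_0}\le(1+\omega)y_j^2$.
By induction,
\begin{equation}
\label{eqn:deviation}
\|D_j\|_{40}\le C\min\big\{\sqrt{V_j},\,y_j\big\}.
\end{equation}

\paragraph{Part (a).}
Let $F_j=|D_{j-1}|/M_{j-1}$.
If $e_j\ne0$, then $z_{j-1}<\zeta_j+F_j$.
In a high round, H\"older's inequality and \eqref{eqn:deviation} therefore give
\[
\|e_j\|_4\le\Big\|\zeta_jM_{j-1}\Big(\frac{\zeta_j+F_j}{z_{j-1}}\Big)^3\Big\|_4
\le C\,d_j\Big(\frac{\sqrt{V_j}}{z_j}\Big)^3 .
\]
In a low round, $e_j\ne0$ also implies $a_j<y_j+F_j$.
Such a round precedes $\tau$, so $\sqrt{V_j}<\kappa z_j$.
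Moreover $x_j\le2\kappa z_j$: if $z_j\ge\frac12$ this holds because $\delta\le\kappa$, and otherwise $x_j\le2x_jy_j\le2\sqrt{V_j}$.
Thus
\[
\|e_j\|_4\le\Big\|\xi_jM_{j-1}\cdot\frac{y_j+F_j}{a_j}\cdot\Big(\frac{\xi_j+F_j}{z_j}\Big)^2\Big\|_4
\le C\kappa^2x_jy_j .
\]

The constants in these two bounds do not depend on $C_1$, $\kappa$, $\varepsilon$ or $\delta$.
We now let $C_1$ be twice the first one.
We then let $\kappa\le\frac14$ be so small that $C_1(4\kappa)^3\le\frac12$ and that the second bound is at most $x_jy_j/400$.

By (P2), $\|R_j\|_4\le\|A_j'\|_4(\|R_{j-1}\|_4+\|e_j\|_4)$.
The product of the factors $\|A_j'\|_4$ over the window is at most $2$.
Consequently,
\[
\|R_{t_1}\|_4\le2y_{t_0}+\sum_{j\in J_1\cup J_2}\theta_jd_j+\frac{\Lambda}{200}\le\hat z-z+\frac{\Lambda}{100}.
\]
Since $p\le\E N_{t_1}\le z+\E R_{t_1}$, part (a) follows.
With \eqref{eqn:deviation} and Lemma~\ref{lem:elementary}, we also get
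\begin{equation}
\label{eqn:fourth-moment}
\|N_{t_1}\|_4\le C(z+\Lambda).
\end{equation}

\paragraph{Parts (b) and (c).}
Now $z\le\eta\le\eta_*$ and $\Lambda\le300z$.
As $y\ge\frac12$, the low rounds after $t_1$ have total share at most $2\Lambda\le\frac12$.
We choose a block $(s,t]$ of consecutive rounds, with $s\ge t_1$, as follows.
\begin{itemize}
\item For (b), starting at $t_1$, form $300$ successive blocks, each contributing between $16$ and $17$ to $\ell(\eta)$.
Take the one whose low rounds have the least total share.
That share is at most $\Lambda/150$.
\item For (c), take a single round $j\in J_3$ with $x_j>\eta$.
It contributes $1$ to $\ell(\eta)$.
\end{itemize}
In both cases the high rounds in $(t_1,t]$ contribute at most $\ell_*$ to $\ell(\eta)$, so their total share is at most $\ell_*(\eta+\delta)\le\frac12$.
All rounds in $(t_1,t]$ thus have total share at most $1$.

Let $\bar N_j$ and $\bar M_j$ be $N_j$ and $M_j$ multiplied by $\prod_{t_1<l\le j}(1-x_l)$.
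For $j\le t$ this factor is at least $\frac13$.
We have $\bar M_j=a_j\bar M_{j-1}\le M_{t_1}$, and \eqref{eqn:unnormalized} gives
\[
\bar N_j\le\big(\bar N_{j-1}-(\bar M_{j-1}-\bar M_j)\big)^++\one[j\text{ low}]\,\xi_j'M_{t_1}.
\]
Iterating up to $s$ and using \eqref{eqn:fourth-moment} shows that $X:=\bar N_s$ has $\|X\|_4\le Cz$.
Iterating from $s$ to $t$ shows that, with $Y:=\bar M_s-\bar M_t$,
\begin{equation}
\label{eqn:block}
p\le3\,\E\bar N_t\le3\,\E(X-Y)^++3\sum_{s<j\le t,\ j\text{ low}}x_j .
\end{equation}
The last term is at most $\Lambda/50$ in case (b), and zero in case (c).

It remains to show that $Y$ is rarely small.
We have $Y=\bar M_s(1-e^{-\Sigma})$, where $\Sigma=\sum_{s<j\le t}x_jT_j$ is independent of $\bar M_s$ by (P1).
Let $\ell'$ be the contribution of the block to $\ell(\eta)$.
For $\lambda>0$, the concavity of the logarithm gives
\[
\E\,e^{-\lambda\Sigma}\le\prod_{s<j\le t}\frac1{1+\lambda x_j}\le(1+\lambda\eta)^{-\ell'} .
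\]
Up to a factor depending only on $r$, the moment $\E\,\Sigma^{-r}$ equals $\int_0^\infty\lambda^{r-1}\,\E\,e^{-\lambda\Sigma}\,d\lambda$.
So it is at most $C\eta^{-r}$ for $r=8$ in case (b), and for $r=\frac12$ in case (c).
Also, $1/(1-e^{-\Sigma})\le1+1/\Sigma$, and $\E\bar M_s^{-r}\le C$ by \eqref{eqn:moments}.
Hence $\E\,Y^{-r}\le C\eta^{-r}$ for the same values of $r$.

By H\"older's inequality, in case (b),
\[
\E(X-Y)^+\le\E\big[X^3Y^{-2}\big]\le\|X\|_4^3\,\big(\E\,Y^{-8}\big)^{1/4}\le Cz^3/\eta^2 ,
\]
and in case (c),
\[
\E(X-Y)^+\le\E\big[X^{5/4}Y^{-1/4}\big]\le\|X\|_4^{5/4}\,\big(\E\,Y^{-1/2}\big)^{1/2}\le Cz\,(z/\eta)^{1/4}.
\]
Substituting into \eqref{eqn:block} finishes the proof of Lemma~\ref{lem:ocs}.
\qed

\section{Conclusions}
\label{sec:conclusions}

Integrality costs nothing in the competitive ratio of edge-weighted online matching once the capacities exceed an absolute constant.
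The proof rests on a multiway OCS that reacts to its own selections while keeping the ranks independent.
Lemmas~\ref{lem:rerank} and~\ref{lem:invariant} do not need small shares, and may be useful in other online rounding problems.

Whether $k_0$ can be taken to be $1$ remains open.
Our argument needs a spread benchmark because it bounds the rounding loss only up to a constant factor, and must outweigh that factor with the surplus.
Part of the factor comes from treating the two martingales in Section~\ref{sec:ocs} separately, since we do not control their correlation.
A sharp analysis of the recursion \eqref{eqn:recursion} for shares of all sizes is a natural next step.

A second question is computational.
Both the shares and the redrawing of ranks are obtained from existence arguments.
It would be interesting to attain the same ratio in polynomial time.

\end{document}
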